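\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{The center of mass, the Wiener index and the diameter\\
of planar branched polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a random branched polymer of $n$ touching discs in the plane
is neither compact nor stretched. For some $c>0$, with probability tending
to one, its diameter and the distance from a typical disc to its center of
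mass lie between $n^{1/2+c}$ and $n^{1-c}$, and its Wiener index exceeds
$n^{5/2+c}$. The bounds come from an exact recursion for the law of the
polymer, which also gives the mean number of edges of its convex hull.

\vspace{3mm}
\textit{A.M.S. Classification.} 60K35 (primary), 60D05, 82B41 (secondary).
\end{abstract}

\section{Introduction}

A branched polymer is a random tree embedded in $\R^d$ so as to avoid
itself. If self-avoidance is dropped, a tree with $n$ vertices occupies a
region of size $n^{1/4}$, and its rescaled mass converges to the integrated
superBrownian excursion (ISE) of Aldous \cite{Aldous}. Derbez and Slade
\cite{DS} showed that the ISE also describes lattice trees in high
dimensions. The simplest statistics of this mean-field picture are well
understood. The Wiener index $w$, that is, the sum of the distances in the
tree over all ordered pairs of vertices, is of order $n^{5/2}$ \cite{Janson}.
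Chassaing and Janson \cite{CJ} deduced from its asymptotics the law of the
center of mass of the ISE.

For $d<8$ the ISE is not expected to be the limit, and the size of a polymer
should grow like $n^\nu$ with $\nu>1/4$. Parisi and Sourlas \cite{PS}
predicted that the problem reduces to a model in dimension $d-2$. Brydges
and Imbrie \cite{BI,BI2} proved such a reduction for polymers made of
touching balls, and obtained $\nu=1/2$ for $d=3$. Kenyon and Winkler
\cite{KW} gave an elementary treatment, and showed that the mean diameter
for $d=3$ is of order $\sqrt n$.

These results concern the projection of the polymer on a subspace of
codimension two. In the plane they give the volume of the space of polymers
but not their size, which was left open in \cite{KW}. Simulations of lattice
models suggest $\nu\approx0.641$ \cite{HNG}. As far as we know, neither of
the deterministic bounds, of orders $n^{1/2}$ and $n$, has been improved by
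a power of $n$, either for this model or for planar lattice trees.

Here we improve both bounds for the planar polymer $\A_n$ of
Brydges and Imbrie. Let $S_n$ be its center of mass, seen from a uniformly
chosen disc. We prove that, for some $c>0$,
\begin{equation}\label{main}
\P\Bigl(n^{1/2+c}\le |S_n|\le\diam\A_n\le n^{1-c}
\ \text{ and }\ w(\A_n)\ge n^{5/2+c}\Bigr)\longrightarrow1 .
\end{equation}
The starting point is an identity (Theorem~\ref{Tbasic}) that writes the law
of $\A_n$ as a signed mixture of unions of two \emph{independent} smaller
polymers. Applied to the convex hull, it gives the upper bound
(Theorem~\ref{Tupper}). Applied to sums over pairs of discs, it shows that
the mean number of discs within distance $r$ of a typical one is
$O(r^{2-\gamma})$, uniformly in $n$, for some $\gamma>0$
(Theorem~\ref{Tlower}). The proofs are self-contained. They do not determine
$\nu$.

\section{Polymers and excluded sets}\label{Sdef}

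Take a tree on $\{1,\dots,n\}$, direct its edges away from $1$, and give
each edge an angle. Put $x_1=0$, and define $x_2,\dots,x_n\in\R^2$ by making
each edge the unit vector with the given angle. This is a \emph{polymer} of
size $n$ if $|x_i-x_j|\ge1$ for all $i\ne j$. The discs of diameter $1$
centered at the $x_i$ then have disjoint interiors and touch along the edges
of the tree, which we call \emph{bonds}.

Counting measure on trees times Lebesgue measure on angles defines a volume
on polymers. Its total mass is denoted by $V_n$, with $V_1=1$. We let $\A_n$
be the set of centers of a polymer drawn from the normalized volume. Its law
is invariant under rotations and reflections and, up to translation, does
not depend on which vertex is put at the origin. A nonzero analytic function
of the angles vanishes only on a null set, so almost surely only the bonds
have length $1$ and no three centers are collinear. For $n\ge2$, let $x,x'$
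be two distinct points of $\A_n$ chosen uniformly, and set
\[
X_n=x'-x,\qquad S_n=\frac1n\sum_{a\in\A_n}(a-x).
\]

For finite sets $A,B\subset\R^2$, the \emph{excluded set} is
\[
\Omega=\{y\in\R^2:\dist(A,B+y)<1\}.
\]
It is the union of the open discs of radius $1$ centered at the differences
$a-b$, with $a\in A$ and $b\in B$. Given one such difference $y_0=a-b$ and a
unit vector $e$, let
\[
O=\{\rho\ge0:\ y_0+\rho e\in\Omega\}.
\]
This is a union of at most $|A||B|$ bounded intervals, and it contains
$[0,1)$. For a function $f$ of $\rho$, let $\Alt_O f$ be the sum of $f$ over
the right endpoints of these intervals, minus its sum over the left
endpoints other than $0$. Thus we place $b$ on top of $a$, pull $B$ away in
the direction $e$, and record a plus sign whenever the overlap ends and a
minus sign whenever it resumes. We have $\Alt_O1=1$ and, for locally
absolutely continuous $f$ and any $R\ge0$,
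\begin{equation}\label{alt}
\Alt_O f=f(R)+\int_{O\cap(R,\infty)}f'(\rho)\,d\rho
-\int_{[0,R]\setminus O}f'(\rho)\,d\rho .
\end{equation}

Keeping $A$ and $B$ fixed, choose $a$, $b$ and $e$ independently and
uniformly. Let $\mu$ be the law of $y_0$, and let $q(\rho)$ be the
probability that $\rho\notin O$. Let $\omega$ be the signed measure on
$\partial\Omega$ such that $\int\varphi\,d\omega$ is the mean of
$\Alt_O\varphi(y_0+\rho e)$. It has total mass $1$ and total variation at
most $2|A||B|$. Averaging \eqref{alt} gives, for Lipschitz $\varphi$ and
$R\ge1$,
\begin{equation}\label{omega}
\int\varphi\,d\omega=\int\varphi\,d(\mu*U_R)
+\int\nabla\varphi(y)\cdot H_R(y)\,dy,
\end{equation}
where $U_R$ is the uniform law on the circle of radius $R$, and
\[
H_R(y)=\frac1{2\pi}\int\frac{y-y_0}{|y-y_0|^2}
\Bigl(\mathbf 1_{\{y\in\Omega,\ |y-y_0|>R\}}
-\mathbf 1_{\{y\notin\Omega,\ |y-y_0|\le R\}}\Bigr)\mu(dy_0).
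\]

We write $\E_{k,m}$ for the expectation when $A$ and $B$ are independent
copies of $\A_k$ and $\A_m$, and $a,b,e$ are uniform. The letters $c$ and $C$
denote positive absolute constants, which may change from line to line.

\section{The basic identity}

\begin{thm}\label{Tbasic}
Let $n\ge2$, and let $\Phi$ be a measurable, translation invariant function
of a finite set with two marked points, bounded on polymers of size $n$. Then
\begin{equation}\label{basic}
\E\,\Phi(\A_n,x,x')=\frac1{n-1}\sum_{k=1}^{n-1}\E_{k,n-k}
\Alt_O\Phi\bigl(A\cup(B+y_0+\rho e),\,a,\,a+\rho e\bigr).
\end{equation}
\end{thm}

\begin{proof}
Let $i\neq j$, and direct the bonds on the path from $i$ to $j$ towards $j$.
The corresponding unit vectors $\n$ add up to $x_j-x_i$, so
\begin{equation}\label{one}
\sum_{\text{bonds of the path}}\frac{\n\cdot(x_j-x_i)}{|x_j-x_i|^2}=1 .
\end{equation}
Multiply by $\Phi$ with marks $x_i,x_j$, sum over $i\ne j$, and integrate
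over all polymers. The result is $n(n-1)V_n\,\E\,\Phi(\A_n,x,x')$.

Now sum first over the directed bond. Removing it leaves a polymer $A$ at
its tail and a translate $B+y$ of a polymer $B$ at its head. The bond occurs
in \eqref{one} exactly when $x_i\in A$ and $x_j\in B+y$. The two pieces touch
without overlapping, so $y\in\partial\Omega$.

Conversely, for almost all $A,B$ the differences $a-b$ are distinct, as one
sees by rotating $B$. All but finitely many $y\in\partial\Omega$ then lie on
exactly one of the unit circles centered at these differences. Such a point
$y$ determines the bond, $\n$ is the outer normal to $\Omega$ at $y$, and the
angle of the bond is arc length $ds$ on $\partial\Omega$. Counting the ways
to share the labels and to choose the marks, we find that
$n(n-1)V_n\,\E\,\Phi(\A_n,x,x')$ equals
\begin{multline}\label{cut}
\sum_{k=1}^{n-1}\binom nk k(n-k)V_kV_{n-k}\\
\times\E_{k,n-k}\int_{\partial\Omega}
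\frac{\n\cdot(y-y_0)}{|y-y_0|^2}\,\Phi\bigl(A\cup(B+y),a,b+y\bigr)\,ds .
\end{multline}
The measure $\n\cdot(y-y_0)|y-y_0|^{-2}ds$ is the angle under which $ds$ is
seen from $y_0$. It has a plus sign where the ray from $y_0$ leaves $\Omega$,
and a minus sign where it enters. So the integral in \eqref{cut} is $2\pi$
times the mean over $e$ of $\Alt_O\Phi$.

Taking $\Phi=1$ gives
$n(n-1)V_n=2\pi\sum_k\binom nk k(n-k)V_kV_{n-k}$, and by induction
$V_n=(n-1)!\,(2\pi)^{n-1}$. Hence
$2\pi\binom nk k(n-k)V_kV_{n-k}=nV_n$ for every $k$, which proves
\eqref{basic}.
\end{proof}

We shall use two special cases. If $\Phi$ does not depend on the marks,
\begin{equation}\label{unmarked}
\E\,\Phi(\A_n)=\frac1{n-1}\sum_{k=1}^{n-1}\E_{k,n-k}
\int\Phi\bigl(A\cup(B+y)\bigr)\,\omega(dy).
\end{equation}
Taking instead $\Phi=\mathbf 1_{\{|x'-x|\le r\}}$ gives, for almost every $r$,
\begin{equation}\label{ward}
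\P(|X_n|\le r)=\frac1{n-1}\sum_{k=1}^{n-1}\E_{k,n-k}\,q(r).
\end{equation}

\begin{rem}
The value of $V_n$ is due to Brydges and Imbrie \cite{BI}. Ward identities
between the correlations of one polymer and of two polymers go back to
\cite{BI2}, and \eqref{ward} should be regarded as one of them. What matters
below is that $\Phi$ in \eqref{basic} may depend on the whole configuration.
If only the last endpoint of $O$ were kept, \eqref{basic} would describe an
aggregation of clusters similar to Sutherland's \cite{Suth}. The main
difficulty comes from the other endpoints, with their alternating signs.
\end{rem}

\begin{rem}
In the mean-field model, the variance of the center of mass and the Wiener
index are linked by the identity of \cite{CJ}. Here they are given by the area
and the perimeter of the same random set:
\begin{equation}\label{areaper}
\begin{aligned}
\E|S_n|^2&=\frac1{2\pi n}\sum_{k=1}^{n-1}\E_{k,n-k}\,
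\operatorname{area}(\Omega),\\
\E\,w(\A_n)&=\frac n{2\pi}\sum_{k=1}^{n-1}\E_{k,n-k}\,
\operatorname{length}(\partial\Omega).
\end{aligned}
\end{equation}
For the first formula, take $\Phi=|x'-x|^2$ and use
$\E|S_n|^2=\frac{n-1}{2n}\E|X_n|^2$. For the second, repeat the derivation of
\eqref{cut} with each term of \eqref{one} replaced by $1$.
\end{rem}

\section{The convex hull}

Let $\mathcal E(A)$ be the list of the lengths of the edges of the convex hull
of $A$. A segment has two edges, and a point has none. Let $e_1,e_2$ be the
standard basis, and let $A^\flat$ be the translate of $A$ whose lowest point
is at the origin. Define
\[
O^\flat=\{\rho\ge0:\dist(A^\flat,B^\flat+\rho e_1)<1\},
\qquad\Lambda=\sup O^\flat .
\]

\begin{thm}\label{Thull}
For $n\ge2$ and every locally bounded measurable $f$,
\begin{equation}\label{hull}
\E\sum_{\ell\in\mathcal E(\A_n)}f(\ell)
=\sum_{k=1}^{n-1}\frac n{k(n-k)}\,\E_{k,n-k}\Alt_{O^\flat}f .
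\end{equation}
In particular, the mean number of edges of the convex hull of $\A_n$ is
$2\bigl(1+\frac12+\dots+\frac1{n-1}\bigr)$.
\end{thm}

\begin{proof}
Let $\Phi$ equal $f(|x'-x|)$ if the whole set lies weakly to the left of the
directed line from $x$ to $x'$, and $0$ otherwise. The left side of
\eqref{hull} is $n(n-1)\E\,\Phi$. On the right side of \eqref{basic} we may
take $e=e_1$, by rotation invariance. The condition in $\Phi$ then says that
$a$ and $b$ are the lowest points of $A$ and $B$. It does not depend on
$\rho$, and given $A,B$ it has probability $1/(k(n-k))$. This proves
\eqref{hull}. For the last statement, take $f=1$.
\end{proof}

\begin{rem}
The same mean number of edges was found by Baxter \cite{Baxter} for a planar
random walk with $n-1$ steps.
\end{rem}

For $0<\alpha\le1$ and $f(\rho)=\rho^\alpha$, formula \eqref{alt} gives
$\Alt_{O^\flat}f=\int_{O^\flat}f'\le\Lambda^\alpha$. By Jensen's inequality,
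\begin{equation}\label{power}
\E\sum_{\ell\in\mathcal E(\A_n)}\ell^\alpha
\le\sum_{k=1}^{n-1}\frac n{k(n-k)}\bigl(\E_{k,n-k}\Lambda\bigr)^\alpha .
\end{equation}
Let $p_n=\pi+\E\sum_{\ell\in\mathcal E(\A_n)}\ell$. This is the mean
perimeter of the convex hull of the $n$ discs. We need two bounds on
$\Lambda$. The first is an equality when the hulls are replaced by discs.
The second is better when one polymer is much smaller than the other.

\begin{lem}\label{Llambda}
The quantity $\E_{k,m}\Lambda$ is symmetric in $k$ and $m$, and
\begin{align}
\E_{k,m}\Lambda&\le\frac1\pi\sqrt{p_kp_m},\label{L1}\\
\E_{m,k}\Lambda&\le p_k+C\,p_k^{2/3}\,
\E\sum_{\ell\in\mathcal E(\A_m)}\ell^{1/3}.\label{L2}
\end{align}
\end{lem}

\begin{proof}
Symmetry follows by reflecting both polymers in the vertical axis.

For a unit vector $v=(v_1,v_2)$, let
$h_A(v)=\frac12+\max_{a\in A^\flat}a\cdot v$, and let $g$ be the center of
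mass of $A^\flat$. By rotation invariance and Cauchy's perimeter formula,
$h_A(v)-g\cdot v$ has mean $s=p_k/2\pi$ for every $v$. Since
$h_A(-e_2)=\frac12$, we get $\E\,g\cdot e_2=s-\frac12$, and
$\E\,g\cdot e_1=0$ by reflection. Thus
\[
\E\,h_A(v)=s+(s-\tfrac12)v_2,\qquad
\E\,h_B(-v)=t-(t-\tfrac12)v_2,
\]
where $t=p_m/2\pi$. Every $\rho\in O^\flat$ satisfies
$\rho v_1\le h_A(v)+h_B(-v)$, so for $v_1>0$,
\[
v_1\,\E_{k,m}\Lambda\le s+t+(s-t)v_2 .
\]
The choice $v=(2\sqrt{st},\,t-s)/(s+t)$ gives
$\E_{k,m}\Lambda\le2\sqrt{st}$, which is \eqref{L1}.

For \eqref{L2}, let $A$ have size $m$ and $B$ size $k$. Put $D=1+\diam B$, so
that $\E D\le p_k$. If $\rho\in O^\flat$, some point of $A^\flat$ is within
distance $D$ of $\rho e_1$. Hence $\Lambda-D$ is at most the largest abscissa
of a point of the hull of $A^\flat$ with height at most $D$. This point is
reached by following the boundary counterclockwise from the origin, staying
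below height $D$. An edge of length $\ell$ and inclination $\theta$
contributes to the abscissa at most
\[
\min\bigl(\ell,\,D/|\sin\theta|\bigr)\le\ell^{1/3}D^{2/3}|\sin\theta|^{-2/3}.
\]
Averaging over a rotation of $A$ makes each inclination uniform, and
$|\sin\theta|^{-2/3}$ is integrable. Since $D$ is independent of $A$,
\eqref{L2} follows.
\end{proof}

\begin{thm}\label{Tupper}
There is $\nu_+<1$ such that $\E\diam\A_n\le Cn^{\nu_+}$ for all $n$.
\end{thm}

\begin{proof}
It suffices to bound $p_n$. Let $\frac12\le\nu\le1$ and $0<\eps<\frac12$, and
suppose that $p_k\le\Gamma k^\nu$ for all $k<n$. By \eqref{power} and
\eqref{L1}, for $m<n$,
\[
\E\sum_{\ell\in\mathcal E(\A_m)}\ell^{1/3}
\le\Gamma^{1/3}\sum_{j=1}^{m-1}m\bigl(j(m-j)\bigr)^{\nu/6-1}
\le C(\Gamma n^\nu)^{1/3}.
\]
Then \eqref{L2} gives $\E_{k,n-k}\Lambda\le C\Gamma n^\nu(k/n)^{2\nu/3}$.
Apply \eqref{power} with $\alpha=1$, using this bound and its mirror image
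when $\min(k,n-k)\le\eps n$, and \eqref{L1} otherwise. We obtain
\[
p_n\le\pi+\Gamma n^\nu\biggl[C\eps^{2\nu/3}
+\frac1{\pi n}\sum_{\eps n<k<(1-\eps)n}
\Bigl(\frac kn\Bigl(1-\frac kn\Bigr)\Bigr)^{\nu/2-1}\biggr].
\]
As $n\to\infty$, the bracket tends to
\[
C\eps^{2\nu/3}+\frac1\pi\int_\eps^{1-\eps}\bigl(t(1-t)\bigr)^{\nu/2-1}dt .
\]
For $\nu=1$ this is at most $C\eps^{2/3}+1-\frac4\pi\sqrt\eps$, which is less
than $1$ for small $\eps$. Fix such an $\eps$. By continuity there are
$\nu=\nu_+<1$, $\delta>0$ and $n_0$ such that the bracket is at most
$1-\delta$ for $n\ge n_0$. Choose $\Gamma\ge\pi/\delta$ so large that
$p_k\le\Gamma k^\nu$ for $k<n_0$. Then $p_n\le\Gamma n^\nu$ for all $n$, by
induction.
\end{proof}

\section{The mass in a disc}

\begin{thm}\label{Tlower}
There is $\gamma>0$ such that, for all $n\ge2$ and $r\ge1$,
\[
\P(|X_n|\le r)\le \frac{C\,r^{2-\gamma}}n .
\]
\end{thm}

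When two polymers are joined, the squared Fourier transforms of their mass
distributions add up, apart from an interference term. We bound this term in
two ways. Lemma~\ref{Labs} gives an absolute error, which decays
geometrically from one scale to the next. Lemma~\ref{Lrel} gives a relative
error, which on average is square summable over scales. Together they show
that, for most $r$, the density fluctuations on the scale $r$ survive as the
polymer grows. This forces the density to decay like a power of $r$.

For an even function $F$ on $\R^2$, write
$F[A]=\sum_{a,a'\in A}F(a-a')$. By \eqref{unmarked},
\begin{equation}\label{pair}
\begin{gathered}
\E F[\A_n]=\frac2{n-1}\sum_{k=1}^{n-1}\bigl(\E F[\A_k]+I_{k,n-k}(F)\bigr),\\
I_{k,m}(F)=km\,\E_{k,m}\int\mu*F\,d\omega .
\end{gathered}
\end{equation}
As in Wild's treatment of the Boltzmann equation \cite{Wild}, a geometric
random size turns this recursion into a differential equation. For $T\ge1$,
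put $z=1-1/T$, and let $N,N'$ be independent with $\P(N=n)=z^{n-1}/T$,
$n\ge1$. They have mean $T$. Moreover $\P(N+N'=n)=(n-1)z^{n-2}/T^2$, and $N$
is uniform given $N+N'$. Define
\[
u_T(F)=\frac1T\,\E F[\A_N],\qquad Y_T=|X_{N+N'}| .
\]
Multiplying \eqref{pair} by $\P(N+N'=n)$ and summing gives
$\partial_T(T^2u_T)=2Tu_T+2\,\E I_{N,N'}$, that is,
\begin{equation}\label{ode}
\partial_Tu_T(F)=2T^{-2}\,\E I_{N,N'}(F).
\end{equation}
For the kernels used below, all coefficients grow at most polynomially, so
the series converge. In the same way \eqref{ward} gives, for almost every
$\rho$,
\begin{equation}\label{wardT}
\P(Y_T\le\rho)=\E\,\E_{N,N'}\,q(\rho).
\end{equation}

Let $\phi_r(x)=e^{-|x|^2/2r^2}$ and $\psi_r=-r^2\Delta\phi_r$. These are the
Fourier transforms of the positive measures
\[
\alpha_r(d\kappa)=\frac{r^2}{2\pi}e^{-r^2|\kappa|^2/2}d\kappa,\qquad
\beta_r(d\kappa)=r^2|\kappa|^2\alpha_r(d\kappa).
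\]
With $\widehat A(\kappa)=\sum_{a\in A}e^{i\kappa\cdot a}$, we have
$\phi_r[A]=\int|\widehat A|^2d\alpha_r$ and
$\psi_r[A]=\int|\widehat A|^2d\beta_r\ge0$. Hence
\begin{equation}\label{scales}
\frac{\phi_r[A]}{r^2}=\int_r^\infty\frac{\psi_t[A]}{t^2}\,\frac{dt}t .
\end{equation}
For $r\ge1$, set
\[
M(r)=\sup_{n\ge1}\frac1n\,\E\phi_r[\A_n].
\]
Since the centers are at distance at least $1$ from each other,
$1\le M(r)\le Cr^2$. By \eqref{scales}, $\phi_r[A]/r^2$ and $M(r)/r^2$ are
nonincreasing in $r$. It follows that, for $t\ge0$,
\begin{equation}\label{PM}
\P(|X_n|\le tr)\le C(1+t^2)M(r)/n .
\end{equation}
So Theorem~\ref{Tlower} will follow from $M(r)\le Cr^{2-\gamma}$.

\begin{lem}\label{Labs}
For $r\ge1$ and $F\in\{\phi_r,\psi_r\}$, the limit
$u_\infty(F)=\lim_{T\to\infty}u_T(F)$ exists, and
\begin{equation}\label{abs}
|u_T(F)-u_\infty(F)|\le C\,M(r)\bigl(M(r)/T\bigr)^{1/4}.
\end{equation}
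Moreover, there are absolute constants $C_0\ge2$ and $\eps>0$ such that,
with $T_r=C_0M(r)$,
\begin{equation}\label{start}
u_{T_r}(\phi_r)\ge\eps T_r,\qquad\text{and}\qquad
\P(Y_T\le r)<\tfrac12\quad\text{for all }T\ge T_r .
\end{equation}
\end{lem}

\begin{proof}
Write $M=M(r)$ and $\overline M=\sup_Tu_T(\phi_r)$, so that
$\overline M\le M$. We first prove
\begin{equation}\label{err}
\frac1{n-1}\sum_{k=1}^{n-1}|I_{k,n-k}(F)|\le C\,nM\,(\overline M/n)^{1/4}.
\end{equation}
Fix $A$ and $B$ of sizes $k$ and $m=n-k$. Put $G=\mu*\phi_{2r}$ and
$\theta=\sup G\le1$. Both kernels satisfy $|\nabla F|\le Cr^{-1}\phi_{2r}$.
Letting $R\to\infty$ in \eqref{omega} gives
\[
\Bigl|\int\mu*F\,d\omega\Bigr|
\le\frac Cr\int_{\Omega^c}G(y)\int\frac{\mu(dy_0)}{|y-y_0|}\,dy .
\]
The pairs with $|y-y_0|\le r$ contribute at most
$2\pi\theta\int_0^rq(\rho)\,d\rho$ to the double integral. For the others,
note that a disc of radius $t\ge r$ has $\mu$-mass at most
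$\min(1,C\theta t^2/r^2)$. So, for every $y$,
\[
\int_{|y-y_0|>r}\frac{\mu(dy_0)}{|y-y_0|}
\le\int_r^\infty\min\Bigl(1,\frac{C\theta t^2}{r^2}\Bigr)\frac{dt}{t^2}
\le\frac{C\sqrt\theta}r .
\]
Also $\int_{\Omega^c}G=2\pi\int_0^\infty e^{-\rho^2/8r^2}q(\rho)\rho\,d\rho$.
Therefore
\[
\Bigl|\int\mu*F\,d\omega\Bigr|\le C\sqrt\theta\,Q,\qquad
Q=\int_0^\infty q(rt)(1+t)e^{-t^2/8}\,dt\le C .
\]
Since $\phi_{2r}$ is positive definite,
\[
km\,\theta\le\bigl(\phi_{2r}[A]\,\phi_{2r}[B]\bigr)^{1/2}
\le4\bigl(\phi_r[A]\,\phi_r[B]\bigr)^{1/2}.
\]
Thus $|I_{k,m}(F)|\le Cn\,\E_{k,m}\bigl[(\phi_r[A]\phi_r[B])^{1/4}Q\bigr]$.

We now average over $k$. By \eqref{ward} and \eqref{PM}, the average of
$\E_{k,n-k}Q$ is at most $CM/n$. The same holds for $\E_{k,n-k}Q^{4/3}$,
since $Q\le C$. When $T=n$ we have $\P(N=k)\ge c/n$ for $k\le n$, so
\begin{equation}\label{ces}
\frac1{n-1}\sum_{k=1}^{n-1}\E\phi_r[\A_k]\le Cn\overline M .
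\end{equation}
By independence, the average of $\E_{k,n-k}\,\phi_r[A]\phi_r[B]$ is then at
most $Cn^2M\overline M$. H\"older's inequality bounds the left side of
\eqref{err} by $Cn(n^2M\overline M)^{1/4}(M/n)^{3/4}$, as claimed.

By \eqref{ode} and \eqref{err},
\[
|\partial_Tu_T(F)|\le CT^{-2}M^{5/4}\,\E(N+N')^{3/4}\le CM^{5/4}T^{-5/4},
\]
and \eqref{abs} follows by integration.

Next, \eqref{pair}, \eqref{err} and \eqref{ces} give
\[
\frac1n\,\E\phi_r[\A_n]\le C\overline M+CM(\overline M/n)^{1/4}.
\]
The last term is at most $M/2$ when $n\ge C'\overline M$, for a suitable
absolute constant $C'$. For smaller $n$, the left side is at most
$n\le C'\overline M$. Taking the supremum over $n$, we get
$M\le C\overline M$.

So there is $T'$ with $u_{T'}(\phi_r)\ge cM$. Since
$u_T(\phi_r)\le\E N^2/T\le2T$, we have $T'\ge cM/2$. If $T'>T_r$, then
\eqref{abs} gives $u_{T_r}(\phi_r)\ge cM/2$, provided $C_0$ is large. If
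$T'\le T_r$, the geometric law with mean $T_r$ is pointwise at least $T'/T_r$
times the one with mean $T'$, so
$u_{T_r}(\phi_r)\ge(T'/T_r)^2u_{T'}(\phi_r)$. In both cases the first part of
\eqref{start} follows. Finally, \eqref{PM} gives
$\P(Y_T\le r)\le CM\,\E[(N+N')^{-1}]\le CM/T$, which proves the second part
for large $C_0$.
\end{proof}

The next lemma shows that, on average over $T$, the law of $Y_T$ is spread
over a bounded number of scales. Let
$\sigma(T)=\E|\log Y_T-\log Y_T'|$, where $Y_T'$ is an independent copy of
$Y_T$.

\begin{lem}\label{Lspread}
For $T\ge2$,
\[
\int_2^T\sigma(t)\,\frac{dt}t\le C\log T .
\]
\end{lem}

\begin{proof}
We use the subharmonic kernel $F(x)=\log^+|x|$. Put $\varphi=\mu*F$ and take
$R=1$ in \eqref{omega}. Points outside $\Omega$ are at distance at least $1$
from the support of $\mu$, so
$H_1=\frac1{2\pi}\mathbf 1_\Omega\nabla\varphi$ almost everywhere. Hence
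\[
\int\varphi\,d\omega=\int\varphi\,d(\mu*U_1)
+\frac1{2\pi}\int_\Omega|\nabla\varphi|^2\ \ge\ \int\varphi\,d\mu .
\]
The right side is the mean of $F\bigl((a-a')-(b-b')\bigr)$ over independent
uniform $a,a'\in A$ and $b,b'\in B$. Averaging over a rotation of one of the
two polymers, and using subharmonicity again, we obtain
\begin{equation}\label{newton}
I_{k,m}(F)\ge km\,\E_{k,m}\max\bigl(F(a-a'),\,F(b-b')\bigr).
\end{equation}

Let $Z$ be the value of $F$ at the difference of two independent uniform
points of a polymer whose size has the size-biased law $nz^{n-1}/T^2$,
$n\ge1$. Let $Z'$ be an independent copy, and put $\lambda(T)=\E Z$. The two
points coincide with probability $1/T$, and otherwise $Z$ is distributed as
$\log Y_T$. So $\E|Z-Z'|\ge z^2\sigma(T)$. Writing $u(T)=u_T(F)$, we get from
\eqref{ode} and \eqref{newton}
\[
u'(T)\ge2\,\E\max(Z,Z')=2\lambda(T)+\E|Z-Z'|\ge2\lambda(T)+z^2\sigma(T).
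\]
With $l_n=\E F[\A_n]/n^2\in[0,\log n]$, we have
\[
\lambda=T^{-2}\sum_nnz^{n-1}l_n,\qquad u=T^{-2}\sum_nn^2z^{n-1}l_n .
\]
Thus $u=\lambda+z\,(T^2\lambda)'=(2T-1)\lambda+T(T-1)\lambda'$, which gives
\[
\frac u{T^2}-\frac{2\lambda}T=-\frac\lambda{T^2}+z\lambda'\le(z\lambda)' .
\]
Since $u(1)=0$, an integration by parts yields
\[
\int_1^T\Bigl(1-\frac1t\Bigr)^2\sigma(t)\,\frac{dt}t
\le\int_1^T\frac{u'(t)-2\lambda(t)}t\,dt
\le\frac{u(T)}T+\lambda(T)\le C\log T . \qedhere
\]
\end{proof}

We turn to the relative error. Define
\[
s_T(\kappa)=\frac1T\,\E|\widehat{\A_N}(\kappa)|^2,\qquad
\delta_T(\kappa)=\Bigl(\E\,\E_{N,N'}|\widehat\omega(\kappa)|^2\Bigr)^{1/2},
\]
where $\widehat\omega(\kappa)=\int e^{i\kappa\cdot y}\omega(dy)$. Note that
$0<s_T\le2T$, that $u_T(\phi_r)=\int s_T\,d\alpha_r$, and that
$u_T(\psi_r)=\int s_T\,d\beta_r$.

\begin{lem}\label{Lrel}
For all $\kappa$ and $T$,
\begin{equation}\label{rel}
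|\partial_T\log s_T(\kappa)|\le\frac{2\,\delta_T(\kappa)}T ,
\end{equation}
and
\begin{equation}\label{ltwo}
\int_{\{r\ge1:\ T_r\le T\}}\int\delta_T(\kappa)^2\,\beta_r(d\kappa)\,
\frac{dr}r\le C\bigl(1+\sigma(T)\bigr).
\end{equation}
\end{lem}

\begin{proof}
For $F(x)=\cos(\kappa\cdot x)$, we have $u_T(F)=s_T(\kappa)$ and
\[
|I_{k,m}(F)|\le\E_{k,m}\,|\widehat A(\kappa)|\,|\widehat B(\kappa)|\,
|\widehat\omega(\kappa)| .
\]
The Cauchy--Schwarz inequality and the independence of the two polymers give
$|\E I_{N,N'}(F)|\le Ts_T(\kappa)\delta_T(\kappa)$. So \eqref{rel} follows from
\eqref{ode}.

Let $R\ge1$ be a median of $Y_T$. By \eqref{start}, $T_r\le T$ implies
$r\le R$. By \eqref{omega},
\[
\widehat\omega(\kappa)=\widehat\mu(\kappa)\,\widehat U_R(\kappa)
+i\kappa\cdot\widehat H_R(\kappa).
\]
Here $|\widehat\mu|\le1$, and
$|\widehat U_R(\kappa)|^2\le\min\bigl(1,C/(R|\kappa|)\bigr)$ by the usual
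bound on the Bessel function $J_0$. Plancherel's formula, and Jensen's
inequality with respect to $\mu$ in the definition of $H_R$, give
\[
\int|\widehat H_R|^2d\kappa=4\pi^2\int|H_R|^2dy
\le2\pi\int_0^Rq(\rho)\,\frac{d\rho}\rho
+2\pi\int_R^\infty\bigl(1-q(\rho)\bigr)\frac{d\rho}\rho .
\]
By \eqref{wardT}, the expectation of the right side is
$2\pi\,\E|\log Y_T-\log R|$. This is at most $2\pi\sigma(T)$, because $R$ is a
median. Finally, the measure $\int_0^R\beta_r\,dr/r$ has density at most
$C|\kappa|^{-2}\min(1,R^4|\kappa|^4)$. Against this density,
$|\widehat U_R|^2$ has integral at most $C$, and
$|\kappa|^2|\widehat H_R|^2$ has expected integral at most $C\sigma(T)$. This
proves \eqref{ltwo}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tlower}]
Let $L\ge2$ be a large number, to be fixed below. Until then, no constant
depends on $L$. Set
\[
W(r)=\int_{T_r}^{LT_r}\int\delta_T(\kappa)^2\,\beta_r(d\kappa)\,\frac{dT}T .
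\]
Since $2\le T_r\le Cr^2$, formula \eqref{ltwo} and Lemma~\ref{Lspread} give,
for $\rho\ge L$,
\[
\int_1^\rho W(r)\,\frac{dr}r
\le C\int_2^{CL\rho^2}\bigl(1+\sigma(T)\bigr)\frac{dT}T\le C_1\log\rho ,
\]
with $C_1$ an absolute constant. Call $r\ge1$ \emph{good} if $W(r)\le4C_1$.
Then
\begin{equation}\label{bad}
\int_1^\rho\mathbf 1_{\{r\text{ is not good}\}}\frac{dr}r\le\frac14\log\rho,
\qquad\rho\ge L .
\end{equation}

Let $r$ be good. By \eqref{start} and the bound $s_{T_r}\le2T_r$, the set
$\{\kappa:s_{T_r}(\kappa)\ge\eps T_r/2\}$ has $\alpha_r$-measure at least
$\eps/4$. Since $\alpha_r\{r|\kappa|\le t\}\le t^2/2$, its $\beta_r$-measure
is at least an absolute constant $\eps'>0$. By Markov's inequality, it has a
subset of $\beta_r$-measure at least $\eps'/2$ on which
\[
\int_{T_r}^{LT_r}\delta_T(\kappa)^2\,\frac{dT}T\le\frac{8C_1}{\eps'} .
\]
On this subset, \eqref{rel} and the Cauchy--Schwarz inequality give
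$s_{LT_r}(\kappa)\ge\frac12\eps T_r\,e^{-C\sqrt{\log L}}$. We integrate
against $\beta_r$, and then use \eqref{abs} with $T=LT_r$:
\[
u_\infty(\psi_r)\ge M(r)\Bigl(c\,e^{-C\sqrt{\log L}}-CL^{-1/4}\Bigr).
\]
Now fix $L$ so large that the last factor is a positive number $c_0$. Thus
\begin{equation}\label{good}
u_\infty(\psi_r)\ge c_0M(r)\qquad\text{for every good }r .
\end{equation}

By \eqref{scales}, for every $T$,
\[
\int_r^\infty\frac{u_T(\psi_t)}{t^2}\,\frac{dt}t
=\frac{u_T(\phi_r)}{r^2}\le\frac{M(r)}{r^2}.
\]
The integrand is nonnegative, so Fatou's lemma and \eqref{good} give
\[
c_0K(r)\le\frac{M(r)}{r^2},\qquad\text{where}\quad
K(r)=\int_r^\infty\mathbf 1_{\{t\text{ is good}\}}\frac{M(t)}{t^2}\,\frac{dt}t .
\]
The function $K$ is nonincreasing and absolutely continuous, and
$-rK'(r)\ge c_0K(r)$ for almost every good $r$. By \eqref{bad},
$K(r)\le K(1)\,r^{-3c_0/4}$ for $r\ge L$. By \eqref{bad} again, the good
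points of $[r,r^2]$ have measure at least $\frac12\log r$ for $dt/t$. Since
$M(t)/t^2$ is nonincreasing,
\[
\frac{M(r^2)}{r^4}\cdot\frac12\log r\le K(r)\le Cr^{-3c_0/4},\qquad r\ge L .
\]
Hence $M(r)\le Cr^{2-\gamma}$ for all $r\ge1$, with $\gamma=3c_0/8$. The
theorem follows from \eqref{PM}.
\end{proof}

\begin{cor}
There is $c>0$ such that \eqref{main} holds.
\end{cor}

\begin{proof}
Choose $c>0$ with $1-c>\nu_+$ and $(\frac12+c)(2-\gamma)<1$. Clearly
$|S_n|\le\diam\A_n$, and $\P(\diam\A_n>n^{1-c})\to0$ by Theorem~\ref{Tupper}
and Markov's inequality.

Let $r=n^{1/2+c}$, and let $\theta$ be the proportion of the $n^2$ ordered
pairs of centers that are at distance at most $2r$. By Theorem~\ref{Tlower},
$\E\theta\to0$. The centers within distance $r$ of the center of mass are
within distance $2r$ of each other, so their proportion is at most
$\sqrt\theta$. Hence $\P(|S_n|\le r)\le\E\sqrt\theta\to0$. Finally, the
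distance in the tree is at least the Euclidean distance. So
$w(\A_n)\ge2r(1-\theta)n^2$, which is at least $n^{5/2+c}$ when
$\theta\le\frac12$.
\end{proof}

\section{Concluding remarks}

By \eqref{main}, the tree underlying a planar polymer is polynomially longer
than a simple random tree, whose Wiener index is of order $n^{5/2}$. So the
mean-field picture fails already for the abstract tree, and not only for its
embedding.

The constants $\gamma$ and $1-\nu_+$ given by the proofs are effective but
very small, and we have not shown that the exponent $\nu$ exists. We also
have no bound of the form $n^{3-c}$ for the Wiener index. By \eqref{areaper},
this is a question about the perimeter of the excluded set of two
independent polymers. Finally, the proof of Theorem~\ref{Tbasic} uses the
fact that the direction of a bond is the normal to the excluded set. This
has no evident counterpart for uniform trees in $\mathbb Z^2$, and the
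analogue of \eqref{main} for them is not proved here.

\end{document}
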